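\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand\RR{{\mathbb R}}
\newcommand\Sp{{\mathbb S}^2}
\newcommand\cA{{\mathcal A}}
\newcommand\cD{{\mathcal D}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\ngl{O(\mu^{-\infty})}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\sgn{sgn}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[Interior regularity of weak solutions]
{Boltzmann equation without angular cutoff:\\ interior regularity of weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q20, 35B65, 35H10, 82B40}
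\keywords{Boltzmann equation, non-cutoff cross sections, weak solutions, hypoellipticity, velocity averaging.}

\begin{abstract}
We prove that a non-negative distributional solution of the inhomogeneous Boltzmann equation without angular cutoff is smooth on any open set of space-time where, locally, its mass density is bounded below and its entropy density and velocity moments are bounded above. This holds whenever $\gamma+2s>0$. For the remaining $\gamma>-3$ it holds under a subcritical $L^p$ bound in velocity. No derivative, no pointwise bound and no energy or entropy inequality is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the smoothness of non-negative solutions of
\begin{equation}\label{eq}
\cT f:=\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad (t,x)\in\cO,\quad v\in\RR^3,
\end{equation}
where $\cO$ is an arbitrary open subset of $\RR\times\RR^3$. No initial or boundary condition is imposed. With the usual abbreviations $f_*=f(v_*)$, $f'=f(v')$, $f'_*=f(v'_*)$,
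\[
Q(f,f)=\int_{\RR^3}\int_{\Sp}B\,(f'_*f'-f_*f)\,d\sigma dv_*,\qquad
v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
We write $w=v-v_*$, $\hat w=w/|w|$ and $\cos\theta=\hat w\cdot\sigma$. The cross section is supported in $0<\theta\le\pi/2$, and
\begin{equation}\label{B}
B=|w|^\gamma b(\cos\theta),\qquad 0\le b\lesssim\theta^{-2-2s},\qquad b\gtrsim\theta^{-2-2s}\ \text{ for small }\theta,
\end{equation}
with $\gamma>-3$ and $0<s<1$. By a \emph{weak solution} we mean a solution in the sense of distributions, the collision term being given by Maxwell's formula
\begin{equation}\label{weak}
\la Q(f,f),\phi\ra=\iint f_*f\,\cA\phi\,dv_*dv,\qquad
\cA\phi=\frac12\int_{\Sp}B\,(\phi'+\phi'_*-\phi-\phi_*)\,d\sigma .
\end{equation}
We have $|\cA\phi|\lesssim|w|^{\gamma+2}\|\nabla^2\phi\|_{L^\infty}$, so this integral converges under the hypotheses below.

Alexandre, Morimoto, Ukai, Xu and Yang \cite[Theorem 1.1]{AMUXY} proved that, for $\gamma>\max\{-3,-\frac32-2s\}$, a solution is smooth if it is bounded in $H^5_{x,v}$ with all polynomial weights and satisfies a local coercivity estimate. Related results at the same level of regularity are in \cite{AMUXY0,CH}.

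Imbert and Silvestre \cite{IS}, building on \cite{S,ISH,IMS}, then obtained $C^\infty$ estimates for $0\le\gamma+2s\le2$ from bounds on the mass, energy and entropy densities (and on the initial decay if $\gamma\le0$). These are a priori estimates: the solution is assumed to be smooth, periodic in $x$ and rapidly decreasing in $v$. The extension to weak solutions and the existence of interior estimates are both listed as open problems in \cite[\S1.2]{IS}. Other sufficient conditions for classical solutions were found in \cite{FRW,HST2,GHS}, and classical solutions with bounded initial data were constructed in \cite{HST1}. For weak solutions satisfying a family of convex inequalities, Ouyang and Silvestre \cite{OS} proved an $L^\infty$ bound, and Imbert and Loher \cite{IL} proved the appearance of some decay. Deng and Sakamoto \cite{DS} proved a uniqueness theorem for weak solutions, one of which has some logarithmic regularity. We know of no result that derives smoothness from the distributional formulation and macroscopic bounds alone.

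We assume that for each compact subset of $\cO$ there are positive constants $m_0,H_0,E_\ell$ such that, for almost every $(t,x)$ in this subset,
\begin{equation}\label{H1}
\int f\,dv\ge m_0,\qquad \int f\log(1+f)\,dv\le H_0,\qquad \int\la v\ra^\ell f\,dv\le E_\ell\quad(\ell\in\mathbb N).
\end{equation}
When $\gamma+2s\le0$, and only then, we also assume that
\begin{equation}\label{H2}
f\in L^\infty_{\rm loc}(\cO;L^p(\RR^3_v))\qquad\text{for some }p>\frac3{3+\gamma+2s}.
\end{equation}

\begin{theo}\label{main}
Let \eqref{B} hold with $\gamma>-3$ and $0<s<1$. Let $f\ge0$ be a weak solution of \eqref{eq} which satisfies \eqref{H1}, and also \eqref{H2} if $\gamma+2s\le0$. Then
\[
f\in C^\infty(\cO;\cS(\RR^3)).
\]
On a compact subset of $\cO$, each weighted derivative of $f$ is bounded in terms of $B$, $p$, the subset, a compact neighbourhood of it in $\cO$, and the bounds in \eqref{H1}, \eqref{H2} on that neighbourhood.
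\end{theo}

\noindent{\bf Remark.}
{\it
1) The upper bounds in \eqref{H1} and \eqref{H2} follow from the conclusion. So the hypotheses are necessary and sufficient for a non-negative weak solution to belong to $C^\infty(\cO;\cS)$ with positive mass density.

2) For non-negative solutions, Theorem \ref{main} contains \cite[Theorem 1.1]{AMUXY}. There the upper bounds follow from Sobolev embedding, the mass density is continuous, and the coercivity estimate cannot hold near one of its zeros.

3) For $0<\gamma+2s\le2$, a periodic weak solution satisfying \eqref{H1} belongs to the class considered in \cite{IS}. The estimates of that paper therefore apply to it.

4) Two restrictions remain. We do not derive the higher moments from the energy bound, as is possible for periodic classical solutions with $\gamma>0$ \cite{IMS}. We also need \eqref{H2} in the borderline case $\gamma+2s=0$. The exponent in \eqref{H2} is the one known for classical solutions \cite{S,HST2}.
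}
\smallskip

Let us comment on the proof, which uses neither De Giorgi's method nor Schauder estimates. A dyadic block $u$ of $f$ solves a linear kinetic equation, and its size is controlled by the high frequencies of the coefficient of this equation. The coefficient is a velocity average of $f$, so its high frequencies are smaller than those of $f$. Under an entropy bound this gain is only logarithmic, and no power of the frequency may be lost. We therefore measure $u$ by
\[
\int|u|^qF^{1-q}(\log F)^a,\qquad a=\frac{3-q}2,
\]
where $q>1$ is close to $1$ and $F$ is a positive local average of $f$. In this norm the $j$-th block gains the factor $j^{-(q+1)/(2q)}$. These factors are summable in $\ell^q$, which is what the Littlewood--Paley inequality requires.

Several ingredients are borrowed. The coercivity argument is that of \cite{ADVW}. Splitting a collision into a spherical and a radial displacement is in the spirit of \cite{He}. The paradifferential decomposition and $L^q$ estimates on dyadic blocks are standard \cite{BCD}. Velocity averaging goes back to \cite{GLPS}, and its combination with equi-integrability in $v$ to \cite{GSR}. A kinetic dyadic decomposition, together with a negative Sobolev norm on the first argument of $Q$, is used for uniqueness in \cite{DS}.

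Section \ref{s2} contains the estimates on the collision operator, and Section \ref{s3} the proof of Theorem \ref{main}.

\smallskip
{\bf Notations:} We put $z=(x,v)$, with dual variable $(\xi,\eta)$, and $T_yh=h(\cdot-y)$. Fix a radial $\varphi\in C_0^\infty(\RR^3;[0,1])$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Set
\[
S^x_\lambda=\varphi(D_x/\lambda),\qquad S^v_\nu=\varphi(D_v/\nu),\qquad
\Delta_1=S^v_1,\qquad\Delta_n=S^v_n-S^v_{n/2}\quad(n=2,4,8,\dots).
\]
The spectrum of a function is the support of its Fourier transform in $z$. A \emph{multiplier of scale} $(\lambda,\nu)$ is an operator $\pi(D_x/\lambda,D_v/\nu)$, with $\pi$ in a fixed bounded subset of $C_0^\infty(\RR^6)$. To such a scale we attach
\[
d_{\lambda,\nu}(z)=\la(\lambda x,\nu v)\ra,\qquad
\varrho_{\lambda,\nu}=c\,\lambda^3\nu^3d_{\lambda,\nu}^{-7},\qquad\int\varrho_{\lambda,\nu}\,dz=1 .
\]
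Norms without a specified domain are taken on $\RR^7_{t,z}$, and $q'$ is the exponent conjugate to $q$.

\section{Functional analysis of the collision operator}\label{s2}

If $\gamma+2s>0$, put $\beta=\beta_1=0$. Otherwise fix $-\gamma-2s<\beta<\beta_1<3/p'$. Set
\[
\alpha=\min\{s/2,\ \beta+\gamma+2s\}>0,\qquad\ell_0=|\gamma|+3,\qquad k(w)=|w|^{-\beta}+\la w\ra^{\ell_0},
\]
so that $|w|^{\gamma+2s-\alpha}+|w|^{\gamma+2s}+|w|^{\gamma+2}\lesssim k(w)$. By H\"older's inequality, \eqref{H1} and \eqref{H2} give, locally uniformly in $(t,x)$,
\begin{equation}\label{H3}
\sup_v\int(1+|w|^{-\beta_1})\big(\la v_*\ra^\ell+\log(e+f_*)\big)f_*\,dv_*\le C_\ell .
\end{equation}
We write
\[
[g]_\ell=\operatorname*{ess\,sup}_{t,x}\,\sup_v\int(1+|w|^{-\beta_1})\la v_*\ra^\ell|g_*|\,dv_* .
\]
All coefficients $g$ below have $[g]_\ell<\infty$ for every $\ell$. Convolution with $k$ is in $v$ only. Note that
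\begin{equation}\label{kg}
k*|g|\lesssim[g]_{\ell_0}\la v\ra^{\ell_0},\qquad
[\pi*g]_\ell\lesssim\|\la v\ra^\ell\pi\|_{L^1(\RR^6)}[g]_\ell .
\end{equation}

\subsection{Reduction to a spherical operator}
Let $M$ be large. For $\omega\in\Sp$ put $\tilde v=v_*+|w|\omega$ and $\cos\vartheta=\hat w\cdot\omega$, and set
\[
\Phi(w)=|w|^\gamma\big(1-\varphi(M^{1/8}w)\big),\qquad
\tilde b=4\cos\vartheta\;b(\cos2\vartheta)\,{\bf 1}_{M^{-2}\le2\vartheta\le M^{-3/4}} .
\]
At velocity frequency $M$ we shall replace $Q(g,\cdot)$ by
\[
\cL_g\phi(v)=\int g_*\,\Theta\phi(v,v_*)\,dv_*,\qquad
\Theta\phi=\Phi(w)\int_{\Sp}\tilde b\,\big(\phi(\tilde v)-\phi(v)\big)\,d\omega .
\]
Polar coordinates centred at $v_*$ show that $\cL_g$ is symmetric in $L^2(\RR^3_v)$. Moreover, $\cL_g\phi$ is a superposition of products of translates of $g$ and $\phi$. Hence $T_y\cL_g\phi=\cL_{T_yg}T_y\phi$, and the spectrum of $\cL_g\phi$ lies in the sum of the spectra of $g$ and $\phi$.

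Whenever Taylor's formula is used in an angular integral, we first average over the circle on which the angle is constant. The mean of $v'-v$ is then $O(|w|\theta^2)$, and that of $\tilde v-v$ is $O(|w|\vartheta^2)$.

For a function $\zeta(v)$, define
\[
\cK_\zeta\phi=\varphi(M^{1/8}w)\,\cA(\zeta\phi)+\Phi(w)\int_{\Sp}b\,\big((\zeta\phi)'-\zeta\phi\big)\,d\sigma-\zeta(v)\,\Theta\phi .
\]
If $h$ is a constant multiple of $g$, then $g_*h$ is symmetric in $(v,v_*)$, and therefore
\begin{equation}\label{compare}
\iint g_*h\,\cA(\zeta\phi)-\la\cL_g(\zeta h),\phi\ra=\iint g_*h\,\cK_\zeta\phi .
\end{equation}

\begin{lemm}\label{L-K}
Let $c_1=\min\{\alpha/8,\,2-2s\}$. If $|\nabla^i\phi|\le M^i$ for $i\le2$, then
\[
|\cK_\zeta\phi|\lesssim M^{2s-c_1}\|\zeta\|_{C^2}\,k(w).
\]
\end{lemm}

\begin{proof}
Let $\|\zeta\|_{C^2}=1$. Splitting the angular integral at $\theta=1/(M|w|)$ gives $|\cA(\zeta\phi)|\lesssim M^{2s}|w|^{\gamma+2s}$. So the first term of $\cK_\zeta\phi$ is $O(M^{2s-\alpha/8}k)$.

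In the other terms $|w|\ge M^{-1/8}$, so $|w|^\gamma\lesssim M^{s/4}k$ and $|w|^{\gamma+1}\lesssim M^{1/8}k$. The angles $\theta\le M^{-2}$ contribute $O(M^{2s-(2-2s)}|w|^{\gamma+2})$, by Taylor's formula. The angles $\theta\ge M^{-3/4}$ contribute $O(M^{3s/2}|w|^\gamma)$.

For the remaining angles, put $\omega=(\hat w+\sigma)/|\hat w+\sigma|$. Then $\vartheta=\theta/2$, $b\,d\sigma=\tilde b\,d\omega$ and $|v'-\tilde v|\le|w|\theta^2$. Replacing $v'$ by $\tilde v$ thus costs $O(M^{1-3(1-s)/2}|w|^{\gamma+1})=O(M^{3s/2-3/8}k)$. We are left with
\[
\Theta(\zeta\phi)-\zeta\Theta\phi=\Phi\int\tilde b\,(\zeta(\tilde v)-\zeta(v))(\phi(\tilde v)-\phi(v))\,d\omega+\phi\,\Theta\zeta .
\]
The first term is $O(M^s|w|^{\gamma+2s})$ by the Cauchy--Schwarz inequality. The second is $O(M^{1/8-3(1-s)/2}k)$ by Taylor's formula.
\end{proof}

\subsection{Upper bound estimates}
The next lemma shows that $\cL_g$ depends on $g$ only through a norm of negative order.

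\begin{lemm}\label{L-point}
Let $\nu\ge M^{1/8}$, and let $v$ be a point such that $|\nabla^i\phi(v+y)|\le\nu^i\la\nu y\ra^s$ for $i\le3$ and all $y$. Then
\[
|\cL_g\phi(v)|\lesssim\nu^{2s}A_g(v),\qquad\text{where}\quad
A_g:=\sum_nn^{-\alpha}\,k*|\Delta_ng|\lesssim k*|g| .
\]
\end{lemm}

\begin{proof}
Put $j=\tilde v-v$, so that $|j|\sim|w|\vartheta$, and let $I(\psi)=\int\tilde b\,(\psi(j)-\psi(0))\,d\omega$. Assume $\nu|w|\gtrsim1$. Suppose that $|\nabla^i\psi(j)|\le\nu^i$ for $\nu|j|\le1$, $i\le2$, and that $|\psi(j)|\le(\nu|j|)^{s+\alpha}$ for $\nu|j|\ge1$. Since $s+\alpha<2s$,
\begin{equation}\label{I}
|I(\psi)|\lesssim\int_0^\infty\vartheta^{-1-2s}\min\big\{(\nu|w|\vartheta)^2,(\nu|w|\vartheta)^{s+\alpha}\big\}\,d\vartheta\lesssim(\nu|w|)^{2s}.
\end{equation}
In particular $|\Theta\phi|\lesssim\nu^{2s}|w|^{\gamma+2s}$.

Next let $\epsilon=|y|/|w|\le1/2$. There is a similarity $E$ with $Ew=w-y$ and $|E-{\rm Id}|\lesssim\epsilon$, and
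\[
\Theta\phi(v,v_*+y)=\Phi(w-y)\,I\big(\phi(v+E\,\cdot)\big).
\]
Consider $\psi(j)=\phi(v+Ej)-\phi(v+j)$. We have $|\nabla^i\psi|\lesssim\epsilon\nu^i$ for $\nu|j|\le1$, $i\le2$, and $|\psi|\lesssim\min\{1,\epsilon\nu|j|\}\la\nu j\ra^s$ everywhere. So \eqref{I} applies to $c\,\epsilon^{-\alpha}\psi$. Also $|\Phi(w-y)-\Phi(w)|\lesssim\epsilon|w|^\gamma$. It follows that
\[
|\Theta\phi(v,v_*+y)-\Theta\phi(v,v_*)|\lesssim\nu^{2s}|y|^\alpha\big(k(w)+k(w-y)\big).
\]
For $|y|\ge|w|/2$ the same inequality follows from the bound on $\Theta\phi$.

Write $\Delta_n=\Delta_n\tilde\Delta_n$, where $\tilde\Delta_n$ is a slightly wider dyadic block, whose kernel has mean zero for $n\ge2$. As $\beta<3$, the convolution of $k$ with a rapidly decreasing kernel of width $1/n\le1$ is $O(k)$. Hence, with $\tilde\Delta_n$ acting in $v_*$, we get $|\tilde\Delta_n\Theta\phi|\lesssim\nu^{2s}n^{-\alpha}k(w)$. Since $\cL_g\phi=\sum_n\int(\Delta_ng)_*\,\tilde\Delta_n\Theta\phi\,dv_*$, the first inequality follows. The same property of $k$ gives $A_g\lesssim k*|g|$.
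\end{proof}

Let $1<q\le1+s/21$. For a weight $W(t,z)>0$ put $\|h\|_W^q=\int_{\RR^7}|h|^qW$. We call $W$ \emph{temperate} at scale $(\lambda,\nu)$ if
\[
W(t,z+y)\lesssim d_{\lambda,\nu}(y)^{7(q-1)}\,W(t,z).
\]
In this case $\|T_yh\|_W\lesssim d_{\lambda,\nu}(y)^{7/q'}\|h\|_W$. So multipliers of that scale, the operator $S^v_\nu$, and convolution with $\varrho_{\lambda,\nu}$ are all bounded for $\|\cdot\|_W$.

\begin{prop}\label{P-upper}
Let $\nu\ge M^{1/8}$. Let $\Pi$ be a multiplier, and $W$ a temperate weight, of scale $(\lambda,\nu)$. Then
\begin{equation}\label{up1}
\|\Pi\cL_gh\|_W^q\lesssim\nu^{2sq}\int|h|\,A_g^q\,(\varrho_{\lambda,\nu}*|h|)^{q-1}\,W .
\end{equation}
In particular,
\begin{equation}\label{up2}
\|\Pi\cL_gh\|_W\lesssim\nu^{2s}[g]_{\ell_0}\,\|\la v\ra^{2\ell_0}h\|_W .
\end{equation}
\end{prop}

\begin{proof}
Fix $t$. Let $\pi$ be the kernel of $\Pi$, and put $d=d_{\lambda,\nu}(z-z_1)$ and $\bar h=\varrho_{\lambda,\nu}*|h|$. By the symmetry of $\cL_g$,
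\[
\Pi\cL_gh(z)=\int J(z,z_1)h(z_1)\,dz_1,\qquad J(z,z_1)=\cL_{g(x_1)}\big[\pi(x-x_1,v-\cdot)\big](v_1).
\]
Lemma \ref{L-point} gives
\[
|J|\lesssim\lambda^3\nu^{3+2s}A_g(z_1),\qquad\int|J|\,d^s\,dz\lesssim\nu^{2s}A_g(z_1).
\]
For the second bound, apply the lemma at the point $v_1$ to $\phi=\int\pi(x-x_1,v-\cdot)\psi(z)\,d^s\,dz$, and take the supremum over $|\psi|\le1$.

By H\"older's inequality and the first bound,
\begin{align*}
|\Pi\cL_gh(z)|^q&\le\Big(\int|hJ|\,(A_gd^7)^{q-1}dz_1\Big)\Big(\int|hJ|\,(A_gd^7)^{-1}dz_1\Big)^{q-1}\\
&\lesssim\big(\nu^{2s}\bar h(z)\big)^{q-1}\int|hJ|\,(A_gd^7)^{q-1}dz_1 .
\end{align*}
Now $(\bar h^{q-1}W)(z)\lesssim d^{14(q-1)}(\bar h^{q-1}W)(z_1)$, and $21(q-1)\le s$. Multiplying by $W(z)$ and integrating in $z$ with the second bound gives \eqref{up1}. Then \eqref{up2} follows from \eqref{kg}, H\"older's inequality and $\|\bar h\|_W\lesssim\|h\|_W$.
\end{proof}

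\subsection{Coercivity}

\begin{lemm}\label{L-coer}
Let $g\ge0$ be supported in $|v|\le R_0$, with $\int g\ge m_0/4$ and $\int g\log(1+g)\le H_0$. Then for $\mu\ge2$ and $G\in L^2(\RR^3)$,
\[
\iiint_{1\le\mu\vartheta\le2}g_*\,\frac{|G(\tilde v)-G(v)|^2}{\vartheta^{2+2s}}\,d\omega dvdv_*
\gtrsim\mu^{2s}\int\min\Big\{1,\frac{|\eta|^2}{\mu^2}\Big\}|\hat G(\eta)|^2d\eta,
\]
with a constant depending only on $s,m_0,H_0,R_0$.
\end{lemm}

\begin{proof}
Let $e$ be a bounded function. The operator $G\mapsto\int e(\hat w\cdot\omega)G(|w|\omega)\,d\omega$ acts as a scalar on the spherical harmonics of each degree. It therefore commutes with the Fourier transform. Apply this to $G(v_*+\cdot)$, and put $\tilde\eta=|\eta|\omega$. Up to a constant, the left hand side becomes
\[
\iiint_{1\le\mu\vartheta\le2}g_*\,\vartheta^{-2-2s}\,\big|e^{iv_*\cdot\tilde\eta}\hat G(\tilde\eta)-e^{iv_*\cdot\eta}\hat G(\eta)\big|^2d\omega d\eta dv_*,
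\]
where $\vartheta$ is now the angle between $\eta$ and $\omega$. Expanding the square, we see that its integral against $g_*$ is at least $(\hat g(0)-|\hat g(\tilde\eta-\eta)|)\,|\hat G(\eta)|^2$. Also $|\tilde\eta-\eta|\sim|\eta|/\mu$.

It remains to recall from \cite{ADVW} that $\hat g(0)-|\hat g(y)|\gtrsim\min\{1,|y|^2\}$. Indeed, this difference equals $2\int g\sin^2(y\cdot v/2+\theta_0)\,dv$ for some $\theta_0$. The part of the ball $|v|\le R_0$ where $|\sin(y\cdot v/2+\theta_0)|\le\epsilon\min\{1,|y|\}$ has measure $O(\epsilon)$. By the entropy bound, it carries at most half of the mass when $\epsilon$ is small.
\end{proof}

\section{Full regularity of solutions}\label{s3}

From now on $f$ is as in Theorem \ref{main}. For $r\ge0$, we say that ${\bf H}(r)$ holds if, for every $\chi\in C_0^\infty(\cO)$,
\[
\big\|\big(1-S^x_{\nu^{1+2s}}S^v_\nu\big)(\chi f)\big\|_{L^1}\le C_\chi\,\nu^{-r}\qquad(\nu\ge1).
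\]
Clearly ${\bf H}(0)$ holds. The bound persists when $\chi f$ is multiplied by a function with bounded derivatives of all orders, as one sees by splitting both factors into low and high frequencies. The main step is the following.

\begin{prop}\label{P-step}
Let $\delta=\min\{\alpha,1-s\}/200$. Then ${\bf H}(r)$ implies ${\bf H}(r+\delta)$.
\end{prop}

Its proof occupies Subsections \ref{ss1}--\ref{ss4}, where we assume ${\bf H}(r)$.

\subsection{Localization and weights}\label{ss1}
Choose $q>1$ so close to $1$ that
\begin{equation}\label{q}
(r+100)/q'\le\delta,\qquad q\beta\le\beta_1,
\end{equation}
and put $a=(3-q)/2\in(0,1)$. Then $21(q-1)\le s$, $3/q'\le\alpha/4$ and $c_1\ge25\delta$.

Let $\chi_1,\chi_2\in C_0^\infty(\cO)$, with $|\chi_1|\le1$, $0\le\chi_2\le1$, and $\chi_2=1$ near $\supp\chi_1$. Put $f_i=\chi_if$. The constants in \eqref{H1} now refer to $\supp\chi_2$. Fix $\varepsilon\in(0,1/4)$ so small that
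\begin{itemize}
\item $\chi_2=1$ within distance $4\varepsilon$ of $\supp\chi_1$;
\item if $g\ge0$ and $\int g\log(1+g)\,dv\le H_0$, then $g$ has mass at most $m_0/8$ in every ball of radius $4\varepsilon$.
\end{itemize}
Take a smooth partition of unity $\sum\zeta_{v_0}=1$ by non-negative translates of one function, where $v_0\in\frac\varepsilon2\mathbb Z^3$ and $\zeta_{v_0}$ is supported in $|v-v_0|\le\varepsilon$. For each $v_0$ we write
\[
\zeta=\zeta_{v_0},\qquad h=\zeta f_1,\qquad
\cN=\big\{{\rm dist}((t,x),\supp\chi_1)\le2\varepsilon,\ |v-v_0|\le2\varepsilon\big\}.
\]

The ellipticity of the collision operator degenerates for large velocities, so the dyadic decomposition must depend on $v_0$. Let $K=K_0\la v_0\ra^{C_0}$, where $K_0\ge100$ and $C_0\ge\ell_0/s$ will be chosen later. For dyadic $\mu$ put
\begin{gather*}
\lambda=K\mu^{1+2s},\qquad M=K^2\mu,\qquad\mu_0=\mu/K,\\
S_\mu=S^x_\lambda S^v_M,\qquad P=P_\mu=S_{2\mu}-S_\mu,\qquad\tilde P=S_{8\mu}-S_{\mu/4},\qquad u=P_\mu h .
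\end{gather*}
The operator $\cL$ is always taken with this $M$. On the spectrum of $u$ we have $|\xi|\le16\lambda$ and $|\eta|\le4M$, and either $|\xi|\ge\lambda$ or $|\eta|\ge M$. The symbol of $\tilde P$ equals $1$ within distance $\lambda/2$ in $\xi$, and $M/2$ in $\eta$, of the support of the symbol of $P$. With $\varrho=\varrho_{\mu_0^{1+2s},\,\mu_0}$, we define
\[
F=e^{1/(q-1)}+\varrho*f_2,\qquad W=W_\mu=F^{1-q}(\log F)^a,\qquad X_\mu=\|u\|_W .
\]

We use the following conventions. Constants $C$, including exponents, and those implied by $\lesssim$, do not depend on $\mu$, $v_0$, $K$, or the parameter $\Lambda$ introduced in Subsection \ref{ss3}. Constants $C_m$ may depend in addition on $m$, $K_0$ and $C_0$. We say that $\mu$ is \emph{large} if $\mu\ge K^N$, where $N$ is a sufficiently large constant, chosen after $K_0,C_0,m$. For large $\mu$, $\ngl$ denotes a quantity bounded by $C_n\mu^{-n}$ for every $n$.

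By \eqref{weak}, $\cT h$ is a bounded function of $(t,x)$ with values in the dual of $C^2_b(\RR^3_v)$, and it is supported in $\supp h$. Thus $u$ is Lipschitz in $t$, vanishes outside a fixed time interval, and is of Schwartz class in $z$. At distance at least $\varepsilon/2$ from $\supp h$, the functions $u$, $\tilde Ph$, $\cT u$, and their images under the multipliers used below, are $\ngl\la z\ra^{-n}$ for every $n$. In integrals containing one of these functions we may therefore restrict to $\cN$, and replace $\la v\ra$ by $\la v_0\ra$, with an error $\ngl$.

Finally, put $U_\tau G(t,x,v)=G(t-\tau,x-\tau v,v)$.

\begin{lemm}\label{L-W}
Let $\mu$ be large.

{\rm 1)} $W$ is temperate at scale $(\mu_0^{1+2s},\mu_0)$, and hence at all finer scales. Moreover $|\nabla^i_vW|\lesssim\mu_0^iW$ for $i\le3$, $W_{2\mu}\sim W_\mu$, and $\mu^{-3(q-1)}\lesssim W\lesssim1$.

{\rm 2)} For almost all $(t,x)$ and all $v_*$,
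\[
\int_{|v-v_0|\le1}(1+|w|^{-\beta_1})\,F\log F\,dv\lesssim1 .
\]

{\rm 3)} When $(t,x)$ is within distance $3\varepsilon$ of $\supp\chi_1$,
\begin{equation}\label{TF}
\cT F\ge-C\la v\ra^{\ell_0}\mu_0^{2s}F,\qquad\cT W\le C\la v\ra^{\ell_0}\mu_0^{2s}W .
\end{equation}
Consequently, for $0\le\tau\le\mu^{-2s}$,
\begin{equation}\label{UF}
U_\tau({\bf 1}_\cN F)\lesssim F,\qquad\|U_\tau G\|_W\lesssim\|G\|_W+\|G\|_{L^q(\RR^7\setminus\cN)} .
\end{equation}
\end{lemm}

\begin{proof}
Let $d=d_{\mu_0^{1+2s},\mu_0}$. We have $\varrho(z+y)\lesssim d(y)^7\varrho(z)$ and $|\nabla_v^i\varrho|\lesssim\mu_0^i\varrho$, and $F$ inherits both properties. Also $F\lesssim\mu^3$. For $\log F\ge1/(q-1)$, the function $\Psi(F)=F^{1-q}(\log F)^a$ satisfies
\[
1-q\le F\Psi'/\Psi\le0,\qquad|F^i\Psi^{(i)}|\lesssim\Psi .
\]
This gives 1). Part 2) follows from \eqref{H3} and Jensen's inequality.

For 3), we write
\[
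\cT F=(v\cdot\nabla_x\varrho)*f_2+\varrho*\big((\cT\chi_2)f\big)+\varrho*\big(\chi_2Q(f,f)\big).
\]
This shows that $F$ is locally Lipschitz, with $|\cT F|\lesssim\mu^C$ everywhere. The first term is $O(\mu_0^{2s}F)$. The second is $O(1)$ in the region considered, because $\varrho\lesssim1$ for $|x|\ge\varepsilon$.

For the third term, let $\phi>0$ be $\varrho(x_1,v_1-\cdot)$ for some $(x_1,v_1)$. On a ball of radius $1/\mu_0$ centred at $v$ we have $|\nabla^i\phi|\lesssim\mu_0^i\phi(v)$. If $\mu_0|w|\le1$, this gives
\[
|\cA\phi|\lesssim\mu_0^2|w|^{\gamma+2}\phi(v)\le\mu_0^{2s}|w|^{\gamma+2s}\phi(v).
\]
If $\mu_0|w|>1$, use Taylor's formula for $\theta\le1/(\mu_0|w|)$, and discard the positive terms $\phi',\phi'_*$ for larger $\theta$. In both cases
\[
\cA\phi\ge-C\mu_0^{2s}k(w)(\phi+\phi_*).
\]
So the third term is at least $-C\mu_0^{2s}\varrho*(\la v\ra^{\ell_0}f_2)$. Since $\int\sup_{|v|\ge1}\varrho(x,v)\,dx\lesssim1$, we have $\varrho*(\la v\ra^{\ell_0}f_2)\lesssim\la v\ra^{\ell_0}F$. This proves the inequality for $F$. The one for $W$ follows because $\Psi$ is decreasing.

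Finally, integrate \eqref{TF} along the characteristics issued from $\cN$. Since $\tau\mu_0^{2s}\la v_0\ra^{\ell_0}\le1$, we obtain \eqref{UF}.
\end{proof}

The entropy bound also gives a rough estimate, valid for \emph{all} dyadic $\mu\ge1$:
\begin{equation}\label{rough}
X_\mu\le C_m\la v_0\ra^{-m}\qquad\text{for every }m .
\end{equation}
Indeed $|u|\lesssim K^C\varrho*f_2\le K^CF$, so that
\[
X_\mu^q\lesssim K^C\int|u|(\log F)^a\lesssim K^C\|u\|_{L^1}^{1-a}\Big(\int(\varrho*f_2)\log F\Big)^a .
\]
The last integral is bounded, by Jensen's inequality. Moreover $\|u\|_{L^1}\lesssim\|h\|_{L^1}\le C_m\la v_0\ra^{-m}$ for every $m$.

\subsection{Hypoelliptic estimate for a dyadic block}\label{ss2}
Fix a non-negative Schwartz function on $\RR^6$, with integral $1$ and spectrum in the unit ball. Let $S^+$ be the associated multiplier of scale $(\lambda K^{-5},MK^{-5})$. Put
\[
g=S^+f_2\ge0,\qquad R=\cT u-\cL_gu .
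\]

\begin{prop}\label{P-lin}
If $K_0$ and $C_0$ are large enough, then for large $\mu$,
\[
X_\mu\lesssim\la v_0\ra^C\mu^{-2s}\|R\|_W+\ngl .
\]
\end{prop}

\begin{proof}
Write $X=X_\mu$, $\psi=|u|^{q/2}\sgn u$ and $G=W^{1/2}\psi$, so that $\|G\|_{L^2}^2=X^q$.

\smallskip
\emph{Step 1: energy estimate.}
For real $u_1,u_2$, the quantity $|u_2|^q-|u_1|^q-q|u_1|^{q-2}u_1(u_2-u_1)$ is at least
\[
c\,(u_2-u_1)^2(|u_1|+|u_2|)^{q-2}\gtrsim\big(|u_2|^{q/2}\sgn u_2-|u_1|^{q/2}\sgn u_1\big)^2 .
\]
Multiply $\cT u=\cL_gu+R$ by $qW|u|^{q-2}u$ and integrate over $\RR^7$. All integrals converge absolutely, because $\tilde b$ is bounded. By the symmetry of $\cL_g$,
\[
c\,\cD\le\int|u|^q(\cT W+\cL_gW)+qX^{q-1}\|R\|_W,
\]
where
\[
\cD=\int W(v)\,g_*\,\Phi\,\tilde b\,\big(\psi(\tilde v)-\psi(v)\big)^2d\omega dv_*dzdt .
\]
Lemma \ref{L-point} with $\nu=\mu_0$, together with Lemma \ref{L-W}, gives $|\cL_gW|\lesssim\la v\ra^{\ell_0}\mu_0^{2s}W$. With \eqref{TF} we obtain
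\begin{equation}\label{D}
\mu^{-2s}\cD\lesssim\la v_0\ra^{\ell_0}K^{-2s}X^q+X^{q-1}\mu^{-2s}\|R\|_W+\ngl .
\end{equation}

\emph{Step 2: high frequencies in $v$.}
Let $(t,x)$ be within distance $2\varepsilon$ of $\supp\chi_1$. Then $g(t,x,\cdot)$ has mass at least $m_0/2$ and bounded energy. Its entropy is at most $H_0$, by Jensen's inequality. So, for a fixed $R_0$, Lemma \ref{L-coer} applies to the restriction of $g$ to $\{|v_*|\le R_0,\ |v_*-v_0|\ge4\varepsilon\}$.

Take $v_*$ in this set and $1\le\mu\vartheta\le2$. Then $\tilde b\gtrsim\vartheta^{-2-2s}$ and $|\tilde v-v|\lesssim\la v\ra/\mu$. The region $|v-v_0|>2\varepsilon$ therefore contributes $\ngl$ to the left hand side in Lemma \ref{L-coer}. In the region $|v-v_0|\le2\varepsilon$ we have $\Phi\gtrsim\la v_0\ra^{-|\gamma|}$, and by Lemma \ref{L-W},
\[
|G(\tilde v)-G(v)|^2\lesssim W(v)\,|\psi(\tilde v)-\psi(v)|^2+\la v_0\ra^2K^{-2}G(\tilde v)^2 .
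\]
The other values of $(t,x)$ contribute $\ngl$. Let $\hat G$ be the Fourier transform in $v$. From Lemma \ref{L-coer} and \eqref{D},
\begin{align*}
\Gamma&:=K^{-2}X^q+\int\min\Big\{1,\frac{|\eta|^2}{\mu^2}\Big\}|\hat G|^2\,d\eta dxdt\\
&\lesssim\la v_0\ra^C\big(K^{-2s}X^q+X^{q-1}\mu^{-2s}\|R\|_W\big)+\ngl .
\end{align*}

For a translation $y$ in $v$, Plancherel's formula and Lemma \ref{L-W} give $\int W|T_y\psi-\psi|^2\lesssim\la\mu y\ra^4\Gamma$. Moreover
\[
|T_yu-u|^q\lesssim|T_y\psi-\psi|^q\,(|T_y\psi|+|\psi|)^{2-q}.
\]
By H\"older's inequality, $\|T_yu-u\|_W\lesssim\la\mu y\ra^3\,\Gamma^{1/2}X^{1-q/2}$. Integrating against the kernel of $S^v_\mu$, we find
\begin{equation}\label{high}
\|(1-S^v_\mu)u\|_W\lesssim\la v_0\ra^C\Big(K^{-s}X+\big(X\mu^{-2s}\|R\|_W\big)^{1/2}\Big)+\ngl .
\end{equation}

\emph{Step 3: low frequencies in $v$.}
Let $\tau_0=5\mu/\lambda=5K^{-1}\mu^{-2s}$. Then
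\[
u=U_{\tau_0}u+\int_0^{\tau_0}U_\tau\cT u\,d\tau,
\]
and $U_\tau$ moves the frequency $(\xi,\eta)$ to $(\xi,\eta-\tau\xi)$. On the spectrum of $S^v_\mu u$ we have $|\eta|\le2\mu$, hence $|\xi|\ge\lambda$. So $S^v_\mu U_{\tau_0}S^v_\mu u=0$. On the spectrum of $\cT u$ we have $\tau_0|\xi|\le80\mu$. With $\Pi=S^x_{16\lambda}S^v_{100\mu}$, it follows that
\[
S^v_\mu u=S^v_\mu U_{\tau_0}(1-S^v_\mu)u+\int_0^{\tau_0}S^v_\mu U_\tau\Pi\,\cT u\,d\tau .
\]
We apply \eqref{UF}, then write $\cT u=\cL_gu+R$ and use \eqref{up2} at scale $(\lambda,\mu)$. This gives
\[
\|S^v_\mu u\|_W\lesssim\|(1-S^v_\mu)u\|_W+K^{-1}\big(\la v_0\ra^CX+\mu^{-2s}\|R\|_W\big)+\ngl .
\]
Add this to \eqref{high}. If $K_0$ and $C_0$ are large, the terms linear in $X$ are absorbed by the left hand side, and Young's inequality completes the proof.
\end{proof}

\subsection{Estimate of commutators}\label{ss3}
Let $\ell_1=\ell_0+2$. We measure coefficients by
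\[
Y(G)=\sum_nn^{-\alpha}\|\la v\ra^{\ell_1}\Delta_nG\|_{L^q}.
\]
Interpolation between $L^1$ and a weighted $L^\infty$ space gives
\begin{equation}\label{Y1}
\|\la v\ra^{\ell_1}\Delta_nG\|_{L^q}\lesssim n^{3/q'}\|G\|_{L^1}^{1/q}\,[G]_{\ell_1q'}^{1/q'} .
\end{equation}
In particular $Y(f_1)<\infty$. For $\Lambda\ge1$ define
\[
\varpi(\nu)=\min\{\nu,\Lambda\}^{r+\delta},\qquad
Z=1+\sup_{\nu\ge1}\varpi(\nu)\,Y\big((1-S^x_{\nu^{1+2s}})f_1\big).
\]
The truncation at $\Lambda$ makes $Z$ finite.

\begin{lemm}\label{L-R}
For every $m$ and for large $\mu$,
\[
\mu^{-2s}\|R\|_W\le C\la v_0\ra^CK^{-1}\sum_{\mu/4\le\mu'\le4\mu}X_{\mu'}+C_m\la v_0\ra^{-m}\frac Z{\varpi(\mu)} .
\]
\end{lemm}

\begin{proof}
Let $S^-=S^x_{\lambda K^{-10}}S^v_{MK^{-10}}$ and $S'=S^x_{\lambda K^{-11}}S^v_{MK^{-11}}$. By ${\bf H}(r)$,
\begin{equation}\label{Hr}
\|(1-S')f_i\|_{L^1}\lesssim K^C\mu^{-r}\qquad(i=1,2).
\end{equation}
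Write $f_2=g+g_0+g_1$, where
\[
g_0=(1-S^+)S^-f_2,\qquad g_1=\Sigma f_2,\qquad\Sigma=(1-S^+)(1-S^-).
\]
Then $R=R_1+\dots+R_5$, with
\begin{gather*}
R_1=[\cT,P]h,\qquad R_2=[P,\cL_g]h,\qquad R_3=P\cL_{g_0}h,\\
R_4=P\cL_{g_1}h,\qquad R_5=P(\cT h-\cL_{f_2}h).
\end{gather*}

\emph{The terms $R_1,R_2,R_3$.}
Since spectra add, $h$ may be replaced by $\tilde h=\tilde Ph$ in these three terms. The commutator $[\cT,P]$ is $\lambda/M=K^{-1}\mu^{2s}$ times a multiplier of scale $(\lambda,M)$. If $\pi$ is the kernel of $P$, then
\[
R_2=\int\pi(y)\,S_{32\mu}\,\cL_{T_yg-g}\,T_y\tilde h\,dy .
\]
The scales of $P$, $S^+$ and $S^-$ are in the ratio $K^5$. So \eqref{kg} gives
\[
[T_yg-g]_{\ell_0}\lesssim K^{-5}d_{\lambda,M}(y)^C,\qquad[g_0]_{\ell_0}\lesssim K^{-5}.
\]
We apply \eqref{up2} at scale $(\lambda,M)$, noting that $K^{-5}M^{2s}\le K^{-1}\mu^{2s}$. Thus
\[
\mu^{-2s}\|R_1+R_2+R_3\|_W\lesssim\la v_0\ra^CK^{-1}\|\tilde h\|_W+\ngl,
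\]
and $\|\tilde h\|_W\lesssim\sum_{\mu/4\le\mu'\le4\mu}X_{\mu'}$.

\smallskip
\emph{The term $R_4$.}
As $\cL$ acts in $v$ only, $R_4=P\cL_{\chi_1g_1}(\zeta f_2)$. Also $\varrho_{\lambda,M}*(\zeta f_2)\lesssim K^CF$. By \eqref{up1},
\[
\mu^{-2sq}\|R_4\|_W^q\lesssim K^C\int\zeta f_2\,(\log F)^aA_{\chi_1g_1}^q .
\]
We have $f_2\log F\le f_2\log(e+f_2)+F\log F$. Hence \eqref{H3}, part 2) of Lemma \ref{L-W}, and H\"older's inequality with exponents $1/a$ and $1/(1-a)$ give, for every $m$,
\[
\sup_{v_*}\int\zeta f_2\,(\log F)^a(1+|w|^{-\beta_1})\,dv\le C_m\la v_0\ra^{-m}.
\]
On the other hand, since $q\beta\le\beta_1$,
\[
(k*|G|)^q(v)\lesssim\la v\ra^{q\ell_0}\int(1+|w|^{-\beta_1})\,\la v_*\ra^{q\ell_1}|G_*|^q\,dv_* .
\]
We use this for each term of the sum defining $A_{\chi_1g_1}$. Since $K$ is a power of $\la v_0\ra$ up to a constant, we get for every $m$
\begin{equation}\label{R4}
\mu^{-2s}\|R_4\|_W\le C_m\la v_0\ra^{-m}\,Y(\chi_1g_1).
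\end{equation}

Now $\chi_1g_1=\Sigma f_1+[\chi_1,\Sigma]f_2$, and
\begin{align*}
Y(\Sigma f_1)&\lesssim Y\big((1-S^x_{\lambda K^{-10}})f_1\big)+Y\big((1-S^v_{MK^{-10}})f_1\big)\\
&\lesssim K^CZ/\varpi(\mu)+K^C\mu^{-\alpha+3/q'-r/q}.
\end{align*}
For the last term we used \eqref{Y1}, ${\bf H}(r)$, and the fact that only $n\gtrsim MK^{-10}$ contribute.

The operator $[\chi_1,\Sigma]$ has norm $O(K^C\mu^{-1})$ on $L^1$. Also $\|[\chi_1,\Sigma]S'f_2\|_{L^1}=\ngl$. Indeed, $\Sigma$ annihilates both $S'f_2$ and $(S^x_{\lambda K^{-11}}\chi_1)\,S'f_2$, and $\chi_1$ is smooth. So \eqref{Hr} and \eqref{Y1} give $Y([\chi_1,\Sigma]f_2)\lesssim K^C\mu^{-(r+1)/q}+\ngl$. By \eqref{q}, we conclude that $Y(\chi_1g_1)\lesssim K^CZ/\varpi(\mu)+\ngl$. Together with \eqref{R4}, this is the required bound for $R_4$.

\smallskip
\emph{The term $R_5$.}
Let $|\psi|\le1$ and $\phi=P\psi$, so that $|\nabla_v^i\phi|\lesssim M^i$. By \eqref{weak} and \eqref{compare},
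\[
\int R_5\,\psi=\int(f_2)_*f_1\,\cK_\zeta\phi\,dv_*dzdt+\int\psi\,P\big(\zeta(\cT\chi_1)f\big).
\]
The second integral is $O(K^C\mu^{-r})$ by ${\bf H}(r)$. In the first, split each of $f_1$, $f_2$ and $\zeta$ by $1=S'+(1-S')$, where $S'$ acts on $\zeta$ as $S^v_{MK^{-11}}$.

Consider the term with three low frequency factors. For fixed $w$ and a fixed angular variable, it is a combination of integrals of products of translates of these factors and of $\phi$. It vanishes because of the location of their spectra.

Next, $\|(1-S')\zeta\|_{C^2}=\ngl$. Interpolating \eqref{Hr} with the moment bounds gives
\[
\|\la v\ra^{\ell_0}(1-S')f_i\|_{L^1}\lesssim K^C\mu^{-r+\delta}.
\]
So Lemma \ref{L-K} and \eqref{kg} yield $\|R_5\|_{L^1}\lesssim K^C\mu^{2s-r-24\delta}$. Testing against the kernel of $P$ instead gives $\|R_5\|_{L^\infty}\lesssim K^C\mu^{2s+3}$. By interpolation and \eqref{q},
\[
\mu^{-2s}\|R_5\|_W\lesssim\mu^{-2s}\|R_5\|_{L^q}\lesssim K^C\mu^{-r-2\delta}.
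\]
For large $\mu$ this is at most $C_m\la v_0\ra^{-m}/\varpi(\mu)$, and so are the errors $\ngl$.
\end{proof}

We now fix $K_0$ and $C_0$ so large that Proposition \ref{P-lin} and Lemma \ref{L-R} give, for large $\mu$,
\[
\varpi(\mu)X_\mu\le\frac12\sup_{\mu'\ge1}\varpi(\mu')X_{\mu'}+C_m\la v_0\ra^{-m}Z .
\]
The supremum is finite by \eqref{rough}. For $\mu\le K^N$, the same estimate \eqref{rough} gives $\varpi(\mu)X_\mu\le C_m\la v_0\ra^{-m}$. Hence, for every $m$,
\begin{equation}\label{X}
X_\mu\le C_m\la v_0\ra^{-m}Z/\varpi(\mu)\qquad\text{for all dyadic }\mu\ge1 .
\end{equation}
Since $\cT u=S_{32\mu}(\cL_gu+R)$, Lemma \ref{L-R} and \eqref{up2} also give, for large $\mu$,
\begin{equation}\label{Tu}
\mu^{-2s}\|\cT u\|_W\le C_m\la v_0\ra^{-m}Z/\varpi(\mu).
\end{equation}
From here on, all constants may depend on $K_0$ and $C_0$.

\subsection{Gain of regularity by velocity averaging}\label{ss4}
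It remains to bound $Z$. Put
\[
D_j=S^x_{2^{j+1}}-S^x_{2^j},\qquad\nu_j=2^{j/(1+2s)},\qquad\kappa=\frac{q-1+a}q=\frac{q+1}{2q}.
\]

\begin{lemm}\label{L-av}
For all $j\ge1$ and all dyadic $n$,
\[
\|\la v\ra^{\ell_1}\Delta_nD_jf_1\|_{L^q}\lesssim n^{\alpha/2}\,j^{-\kappa}\,Z/\varpi(\nu_j).
\]
\end{lemm}

\begin{proof}
If $n\ge\nu_j^{1/8}$, then \eqref{Y1}, ${\bf H}(r)$ and \eqref{q} bound the left hand side by
\[
Cn^{\alpha/4}\nu_j^{-r+\delta}\le Cn^{\alpha/2}\nu_j^{-r-2\delta},
\]
which suffices.

Let $n<\nu_j^{1/8}$. Since $f_1=\sum_{v_0}h$, it is enough to prove the estimate for $h$ with an extra factor $\la v_0\ra^{-4}$. We take $m$ large in \eqref{X} and \eqref{Tu}, and this fixes $N$. If $\nu_j\le K^{2N}$, the estimate for $h$ follows from \eqref{Y1}, because $\|h\|_{L^1}$ decays faster than any power of $\la v_0\ra$.

If $\nu_j>K^{2N}$, take the largest dyadic $\mu$ with $\lambda\le2^j$. Then $\Delta_nD_jh=\Delta_nD_j\tilde Ph$, and $\tilde P$ is a sum of five blocks. So it suffices to treat $u=P_\mu h$ when $\mu$ is large and
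\[
\lambda\sim2^j,\qquad n\le\mu^{1/4},\qquad\log\mu\sim j,\qquad\varpi(\nu_j)\lesssim K^C\varpi(\mu).
\]
Let $\tau_1=\mu^{1/2}/\lambda$ and $\cM=\tau_1^{-1}\int_0^{\tau_1}U_\tau\,d\tau$. Then
\[
u=\cM u+\int_0^{\tau_1}(1-\tau/\tau_1)\,U_\tau\cT u\,d\tau .
\]
By part 1) of Lemma \ref{L-W}, the last term contributes at most
\begin{equation}\label{av0}
C\la v_0\ra^{\ell_1}\mu^{-1/2+3/q'}\,\mu^{-2s}\|\cT u\|_W+\ngl .
\end{equation}
In $\cM u$ we may replace $u$ by $u_1+u_2$, with an error $\ngl$, where
\[
u_1=u\,{\bf 1}_\cN\,{\bf 1}_{F\le\mu^{1/16}},\qquad u_2=u\,{\bf 1}_\cN\,{\bf 1}_{F>\mu^{1/16}} .
\]

\emph{The part $u_1$.}
The operator $\la v\ra^{\ell_1}\Delta_nD_j\cM\la v\ra^{-\ell_1}$ is bounded on $L^1$. Take the Fourier transform in $(t,x)$, with dual variables $(\xi_0,\xi)$. The kernel of this operator in $(v,v_1)$ is then supported in $|\xi|\gtrsim\lambda$, and it is bounded by
\[
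Cn^3\la n(v-v_1)\ra^{-4}\,\la\tau_1(\xi_0+\xi\cdot v_1)\ra^{-1}.
\]
Integrating first in the directions orthogonal to $\xi$, we find
\[
\int n^3\la n(v-v_1)\ra^{-4}\la\tau_1(\xi_0+\xi\cdot v_1)\ra^{-2}dv_1\lesssim\frac n{\tau_1|\xi|}\lesssim\mu^{-1/4}.
\]
By the Cauchy--Schwarz inequality, the operator has norm $O(\mu^{-1/8})$ on $L^2$. By interpolation, it has norm $O(\mu^{-1/(4q')})$ on $L^q$. Since $\|u_1\|_{L^q}\le\mu^{1/(16q')}X_\mu$,
\begin{equation}\label{av1}
\|\la v\ra^{\ell_1}\Delta_nD_j\cM u_1\|_{L^q}\lesssim\la v_0\ra^{\ell_1}\mu^{-3/(16q')}X_\mu .
\end{equation}

\emph{The part $u_2$.}
Where $F>\mu^{1/16}$, we have
\[
W^{-1/(q-1)}=F(\log F)^{-a/(q-1)}\lesssim(\log\mu)^{-1-a/(q-1)}F\log F .
\]
By \eqref{UF} and part 2) of Lemma \ref{L-W}, $\int U_\tau({\bf 1}_\cN F\log F)\,dv\lesssim1$ for almost all $(t,x)$. H\"older's inequality in $v$ therefore gives
\[
\int|U_\tau u_2|\,dv\lesssim(\log\mu)^{-\kappa}\Big(\int U_\tau(|u|^qW)\,dv\Big)^{1/q}.
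\]
Thus $\|\cM u_2\|_{L^q_{t,x}L^1_v}\lesssim j^{-\kappa}X_\mu$. By Young's inequality in $v$,
\begin{equation}\label{av2}
\|\la v\ra^{\ell_1}\Delta_nD_j\cM u_2\|_{L^q}\lesssim\la v_0\ra^{\ell_1}n^{3/q'}j^{-\kappa}X_\mu .
\end{equation}
Inserting \eqref{X} and \eqref{Tu} into \eqref{av0}--\eqref{av2} proves the lemma.
\end{proof}

\noindent{\bf Completion of the proof of Proposition \ref{P-step}.}
For $1<q\le2$, the Littlewood--Paley inequality in $x$ gives
\[
\Big\|\sum_{j\ge J}D_jG\Big\|_{L^q}\lesssim\Big\|\Big(\sum_{j\ge J}|D_jG|^2\Big)^{1/2}\Big\|_{L^q}\le\Big(\sum_{j\ge J}\|D_jG\|_{L^q}^q\Big)^{1/q}.
\]
Apply this to $G=\la v\ra^{\ell_1}\Delta_nf_1$, and sum over $n$. Since $\kappa q=(q+1)/2>1$ and $\varpi$ is non-decreasing, Lemma \ref{L-av} yields
\[
\varpi(\nu_J)\,Y\big((1-S^x_{2^J})f_1\big)\lesssim J^{-(q-1)/(2q)}\,Z .
\]
If $2^{J+1}\le\nu^{1+2s}<2^{J+2}$, then $1-S^x_{\nu^{1+2s}}=(1-S^x_{\nu^{1+2s}})(1-S^x_{2^J})$. So the values of $\nu$ above a threshold independent of $\Lambda$ contribute at most $Z/2$ to the supremum defining $Z$. The other values contribute $O(1)$, because $Y(f_1)\lesssim1$. Since $Z$ is finite, $Z\lesssim1$ uniformly in $\Lambda$.

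Letting $\Lambda\to\infty$ in \eqref{X}, we get $X_\mu\le C_m\la v_0\ra^{-m}\mu^{-r-\delta}$. For large $\mu$, H\"older's inequality and $\int_\cN W^{-1/(q-1)}\le\int_\cN F\lesssim1$ give $\|P_\mu h\|_{L^1}\lesssim X_\mu+\ngl$. For the other $\mu$ we use $\|P_\mu h\|_{L^1}\lesssim\|h\|_{L^1}$. Summing over dyadic frequencies, we obtain
\[
\|(1-S_\mu)h\|_{L^1}\le C_m\la v_0\ra^{-m}\mu^{-r-\delta}.
\]
Finally, $(1-S^x_{\nu^{1+2s}}S^v_\nu)S_\mu=0$ whenever $\nu\ge2K^2\mu$. Hence
\[
\big\|(1-S^x_{\nu^{1+2s}}S^v_\nu)h\big\|_{L^1}\lesssim\la v_0\ra^{-4}\nu^{-r-\delta}\qquad(\nu\ge1),
\]
the case $\nu\le2K^2$ being trivial. Summing over $v_0$ gives ${\bf H}(r+\delta)$. \qed

\subsection{Proof of Theorem \ref{main}}
Since $\delta$ does not depend on $r$, Proposition \ref{P-step} shows that ${\bf H}(r)$ holds for every $r$. Let $\chi\in C_0^\infty(\cO)$, and for dyadic $\nu$ put
\[
G_\nu=\big(S^x_{(2\nu)^{1+2s}}S^v_{2\nu}-S^x_{\nu^{1+2s}}S^v_\nu\big)(\chi f).
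\]
Then $\|G_\nu\|_{L^1}=O(\nu^{-r})$ for every $r$. The moment bounds give $\|\la z\ra^\ell G_\nu\|_{L^\infty}=O(\nu^3)$ for every $\ell$. So $\|\la z\ra^\ell G_\nu\|_{L^2}=O(\nu^{-r})$ for all $\ell$ and $r$. By Bernstein's inequality and Sobolev embedding, every Schwartz seminorm of $\chi f(t,\cdot)$ on $\RR^6$ belongs to $L^2(\RR_t)$.

Define a symmetric bilinear map $Q^\sharp$ by $\la Q^\sharp(g,h),\phi\ra=\iint g_*h\,\cA\phi$. It commutes with translations, so it obeys the Leibniz rule. For $g,h\in\cS$, the bound on $\cA\phi$ shows that every weighted derivative of $Q^\sharp(g,h)$ lies in the dual of $C^2_b$. Hence $Q^\sharp$ is continuous from $\cS\times\cS$ to $\cS$. Now
\[
\partial_t(\chi_1f)=-v\cdot\nabla_x(\chi_1f)+(\cT\chi_1)f+Q^\sharp(\chi_2f,\chi_1f),
\]
and the right hand side belongs to $L^1(\RR_t;\cS(\RR^6))$. Thus $\chi_1f\in C(\RR_t;\cS(\RR^6))$ for every cutoff $\chi_1$. Differentiating the same equation repeatedly gives $\chi_1f\in C^\infty(\RR_t;\cS(\RR^6))$.

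Every constant in the argument depends only on $B$, $p$, the cutoffs, and the bounds \eqref{H1}, \eqref{H2} on their supports. This gives the quantitative statement and completes the proof. \qed

\end{document}
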